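\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\MM}{\mathsf M}
\newcommand{\EE}{\mathsf E}
\newcommand{\FF}{\mathsf F}
\newcommand{\RR}{\mathsf R}
\newcommand{\HH}{\mathsf H}
\newcommand{\AAA}{\mathcal A}
\newcommand{\MMM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\id}{id}
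\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\hocolim}{hocolim}

\title{\bf The motivic Steenrod algebra\\ by iteration of a power operation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hoyois, Kelly and {\O}stv{\ae}r proved that the Steenrod operations generate all
bistable operations in mod $\ell$ motivic cohomology, over any base that is essentially
smooth over a field of characteristic different from $\ell$. We give a short proof of
their theorem, the same in every characteristic. It iterates the constant term of the
total power operation of $\MM\Z/\ell\wedge\MM\Z/\ell$, and Levine's effectivity theorem
makes the iteration stabilize. Symmetric powers, resolution of singularities,
alterations, realization functors and the norm residue theorem are not used.
\end{abstract}

{\small\tableofcontents}

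\section{Introduction}

This note revisits \cite{HKO}, where Hoyois, Kelly and {\O}stv{\ae}r determine the
bistable operations in motivic cohomology away from the characteristic, extending
Voevodsky's work in characteristic zero \cite{VoeEM}. We prove their main theorem in its
full generality, without using the results of either paper.

Let $S$ be \emph{essentially smooth} over a field: a Noetherian scheme of finite Krull
dimension that is a cofiltered limit, along affine dominant maps, of smooth schemes over
that field. Fix a prime $\ell\neq\Char S$. Write $\HH^{**}$ for motivic cohomology with
$\Z/\ell$-coefficients, $\MM$ for the spectrum representing it, and $\MMM^{**}$ for its
algebra of bistable operations over $S$. The Bockstein $\beta$, the reduced powers $P^i$
of \cite{VoeRed} and the scalars $\HH^{**}(S)$ generate a subalgebra $\AAA^{**}$. Thus
there are maps
\[\AAA^{**}\hookrightarrow\MMM^{**}\leftarrow\MM^{**}\MM.\]
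An \emph{admissible monomial} of length $r\geq0$ is an expression
\[\theta=\beta^{\epsilon_r}P^{i_r}\cdots\beta^{\epsilon_1}P^{i_1}\beta^{\epsilon_0},
\qquad i_j>0,\quad\epsilon_j\in\{0,1\},\quad i_{j+1}\geq\ell i_j+\epsilon_j.\]
Its bidegree is denoted by $(p_\theta,q_\theta)$.

\begin{theorem}[{\cite[Theorem 1.1]{HKO}}]\label{thm:main}
Let $S$ be essentially smooth over a field and let $\ell\neq\Char S$ be a prime.
\begin{enumerate}
\item The left $\HH^{**}(S)$-module $\MMM^{**}$ is free on the admissible monomials.
Hence $\AAA^{**}=\MMM^{**}$.
\item The map $\MM^{**}\MM\to\MMM^{**}$ is bijective.
\item As an $\MM$-module, $\MM\wedge\MM\simeq\bigvee_\theta\Sigma^{p_\theta,q_\theta}\MM$,
where $\theta$ runs over the admissible monomials.
\end{enumerate}
\end{theorem}

The difficulty is to show that there are no further operations. The proofs in
\cite{VoeEM} and \cite{HKO} do so in three substantial steps.
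\begin{enumerate}
\item[(a)] The motives of Eilenberg--Mac Lane spaces are analyzed through a Dold--Thom
theorem and the motives of symmetric powers.
\item[(b)] Since symmetric powers are singular, the result must be carried back to smooth
schemes. This takes resolution of singularities in \cite{VoeEM}. In \cite{HKO} it takes
Gabber's alterations, the $\ell$dh-topology and a theory of traces on slices.
\item[(c)] A realization functor compares the answer with the topological Steenrod
algebra. In \cite{HKO} this step rests on the norm residue theorem.
\end{enumerate}
Hu \cite{Hu} has recently removed desingularization from (b) in characteristic zero,
keeping the rest of Voevodsky's argument.

We need none of these steps. Put $\EE=\MM\wedge\MM$, and let
$\eta_L,\eta_R\colon\MM\to\EE$ be the inclusions of the two factors. The total power
operation of $\EE$ turns a class $y\in\EE^{0,0}(Y)$ into a Laurent series in the
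generators of the cohomology of $B\mu_\ell$. Each factor of $\EE$ supplies a set of
generators. Let $\Theta(y)$ be the constant term with respect to the right-hand set. For
$x\in\MM^{0,0}(Y)$ we observe the following.
\begin{enumerate}
\item[(i)] $\Theta(\eta_Rx)=\eta_Rx$, because $P^0$ is the identity.
\item[(ii)] $\Theta^r(\eta_Lx)$ is a $\pi_{**}\EE$-linear combination of classes
$\eta_L(\theta x)$ with $\theta\in\AAA^{**}$, because the total operation is
multiplicative.
\item[(iii)] $\Theta$ vanishes on suspensions of spaces, because on a space it is the
$\ell$th power.
\end{enumerate}
By theorems of Levine and Morel, $\MM$ is obtained from the sphere by attaching cells that
are suspensions of spaces. As $\eta_L$ and $\eta_R$ agree on the sphere, (i) and (iii)
give, for finite $Y$,
\[\eta_Rx=\Theta^r(\eta_Lx)\qquad\text{for }r\gg0.\]
The left side determines the value of every operation on $x$, and by (ii) the right side
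involves only Steenrod operations.

Beyond the foundations of motivic homotopy theory, the proof has three inputs: the
properties of the $P^i$ established in \cite{VoeRed}, the finite \'etale norms of Bachmann
and Hoyois \cite{BH}, and the effectivity of $\MM\Z$ \cite{Levine}. None of them depends
on Theorem~\ref{thm:main}, and the last two hold integrally in every characteristic. The
papers \cite{VoeRed} and \cite{Levine} are also inputs to \cite{HKO}. Our method is
stable, and does not recover the unstable results of \cite{VoeEM,HKO}.

Several of the ideas have precedents. Quillen \cite{Quillen} used power operations to find
generators in complex cobordism, and an observation like (iii) underlies Segal's proof of
the Kahn--Priddy theorem \cite{Segal}. Tausendpfund \cite{Taus} adapts Quillen's method,
using norms and the norm residue theorem, to reprove the Hopkins--Morel--Hoyois theorem
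over fields with all $\ell$-power roots of unity. The compatibility of power operations
with the two units of $\EE$ is a familiar source of the Nishida relations; see
\cite{Baker,Wilson} in topology and \cite{BEH} for motivic power operations. Bachmann and
Hopkins \cite{BHop} settle the complementary case $\ell=\Char S$. They too rely on norms
and on Levine's theorem in place of symmetric powers, but they proceed through a model of
Eilenberg--Mac Lane spaces that is special to that case. The iteration of $\Theta$ appears
to be new.

In \S\ref{sec:background} we state the results that we quote. In \S\ref{sec:main} we
deduce Theorem~\ref{thm:main} from a formula for the right unit,
Theorem~\ref{thm:formula}, which is proved in \S\ref{sec:formula}. A consequence for the
dual Steenrod algebra is noted in \S\ref{sec:applications}.

\section{Background}\label{sec:background}

Throughout, $k$ is a perfect field of characteristic different from $\ell$.

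\subsection{Spaces and spectra}\label{sub:spectra}

Let $\SH(S)$ be the stable motivic homotopy category, $\one$ its unit, and
$T=\A^1/(\A^1-0)\simeq S^{2,1}$. We omit $\Sigma^\infty$ and write
$\RR^{p,q}(Y)=[Y,\Sigma^{p,q}\RR]$, so that the $\RR$-cohomology of a pointed space is
reduced. If $\RR$ is a ring spectrum, $t\in\RR^{2,1}(T)$ is the suspension of $1$. If
$\RR$ is an $\MM$-module, permuting sphere coordinates only introduces signs that depend
on the bidegrees. These signs play no role below.

A pointed motivic space is \emph{finite} if it is built by finite homotopy colimits from
objects $X_+$ with $X$ smooth. A spectrum is \emph{finite} if it is isomorphic to
$T^{-n}\wedge X$ for a finite space $X$. A stable map between finite spaces comes from a
map of spaces after smashing with some power of $T$ \cite[Theorem 5.2]{VoeICM}. Hence the
finite spectra form a triangulated subcategory that is closed under $\wedge$ and contains
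all $S^{p,q}$. They are compact and generate $\SH(S)$.

\subsection{The Eilenberg--Mac Lane spectrum}\label{sub:EM}

The spectrum $\MM$ is an oriented commutative ring spectrum, and
$\MM\simeq\hocolim_nT^{-n}\wedge K_n$ with $K_n=K(\Z/\ell(n),2n)$. Both $\MM$ and $K_n$
are preserved by essentially smooth base change (by adjunction for smooth maps, and then by
passage to the limit), and every field is essentially smooth over its prime field
\cite[\S4 and Appendix A]{Hoyois}. Motivic cohomology vanishes in negative weights. For
$X$ smooth and connected over $k$, one has \cite[Lectures 3 and 4]{MVW}
\begin{equation}\label{eq:vanishing}
\HH^{*,0}(X)=\HH^{0,0}(X)=\Z/\ell,\qquad \HH^{p,q}(X)=0\ \text{ for }p>q+\dim X.
\end{equation}

A spectrum is \emph{effective} if it lies in the localizing subcategory generated by the
$X_+$ with $X$ smooth. Let $\underline\pi_i(Y)$ be the Nisnevich sheaf associated with
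$X\mapsto[\Sigma^iX_+,Y]$, where $\Sigma^i=\Sigma^{i,0}$.

\begin{theorem}\label{thm:LM}
The following hold in $\SH(k)$.
\begin{enumerate}
\item \textup{(Levine \cite[Theorem 10.5.1]{Levine})} $\MM\Z$ is the zeroth slice of
$\one$. In particular, $\MM$ is effective.
\item \textup{(Morel \cite[\S\S4--5]{Morel})} $\underline\pi_i(X_+)=0$ for $X$ smooth and
$i<0$.
\end{enumerate}
\end{theorem}

\subsection{Operations in motivic cohomology}\label{sub:operations}

By \cite[Proposition 2.7]{VoeRed}, $\MMM^{**}=\lim_n\MM^{**}(T^{-n}\wedge K_n)$. The
Milnor sequence therefore shows that $\MM^{**}\MM\to\MMM^{**}$ is onto. The $P^i$ are
compatible with extensions of perfect fields, and over $S$ they are defined by pullback
from the prime field.

Let $U_m=\A^m-0$ and $B_m=U_m/\mu_\ell$ over $k$, with the image of $(1,0,\dots,0)$ as
base point. The colimit of the $B_m$ is $B\mu_\ell$. We use four facts from \cite{VoeRed}
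(see \cite{Riou} for corrections to the Adem relations).
\begin{enumerate}
\item[(V1)] The admissible monomials span $\AAA^{**}$ as a left $\HH^{**}(k)$-module
\cite[\S11]{VoeRed}.
\item[(V2)] There are classes $u\in\HH^{1,1}(B_m)$ and $v\in\HH^{2,1}(B_m)$, compatible in
$m$ and zero at the base point, where $v$ is the Chern class of the standard character and
$v^m=0$. The classes $v^j$ and $uv^j$ define an equivalence of $\MM$-modules
\[\MM\wedge B_{m+}\simeq
\bigvee_{0\leq j<m}\bigl(\Sigma^{2j,j}\MM\vee\Sigma^{2j+1,j+1}\MM\bigr).\]
This is the computation of \cite[\S6]{VoeRed}: $B_m$ is the complement of the zero section
in $\OO(-\ell)$ over $\PP^{m-1}$, whose Euler class is zero modulo $\ell$. So the Gysin
sequence splits after smashing with $\MM$, and the projective bundle formula applies.
\item[(V3)] The Bockstein is a graded derivation, $\beta u=v$, $\beta v=0$,
$\sum_iP^iu=u$ and $\sum_iP^iv=v+v^\ell$. For odd $\ell$ one has $u^2=0$ and
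$P^i(xy)=\sum_jP^j(x)P^{i-j}(y)$. For $\ell=2$ these last two identities hold up to
multiples of $\tau\in\HH^{0,1}(k)$ and $\rho\in\HH^{1,1}(k)$ \cite[\S\S6, 8, 9]{VoeRed}.
\item[(V4)] Suppose that $k$ contains a primitive $\ell$th root of unity, and put
$e=-v^{\ell-1}$. For a pointed space $X$ and $x\in\MM^{2n,n}(X)$, Voevodsky's total power
operation for the cyclic covering $U_m\to B_m$ is
\[P(x)=\sum_{0\leq i\leq n}P^i(x)\,e^{n-i}
+\sum_{0\leq i<n}\pm\,\beta P^i(x)\,uv^{\ell-2}e^{n-i-1}.\]
The classes $P^i(x)$ and $\beta P^i(x)$ outside these ranges vanish, and $P^0=\id$. This
is \cite[\S9]{VoeRed}, restricted from $BS_\ell$ to $B\mu_\ell$ by \cite[\S6]{VoeRed}.
\end{enumerate}

\subsection{Norms}\label{sub:norms}

Let $\pi\colon U\to B$ be a finite \'etale map of degree $\ell$ between smooth
quasi-projective $k$-schemes. For a pointed space or spectrum $Y$ over $k$, let $Y_B$ be
its pullback to $B$, and let $N(Y)=\pi_\otimes(Y_U)$ be its norm, which is a pointed space
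or spectrum over $B$. We use the following from \cite{BH}.
\begin{enumerate}
\item[(N1)] The functor $N$ is symmetric monoidal and commutes with $\Sigma^\infty$,
sifted homotopy colimits and base change in $B$. For $X$ smooth and quasi-projective,
$N(X_+)=(R_\pi X_U)_+$, where $R_\pi$ is Weil restriction. The space $N(T)$ is the Thom
space of the vector bundle $R_\pi\A^1=\pi_*\OO_U$. If the covering is trivial, then
$N(Y)=Y_B^{\wedge\ell}$ \cite[\S\S3--5]{BH}.
\item[(N2)] The spectrum $\MM$ is normed. In particular there are ring maps
$\nu\colon N(\MM)\to\MM_B$, compatible with base change in $B$, and $\nu$ is the
$\ell$-fold product if the covering is trivial \cite[\S7 and \S14.1]{BH}.
\end{enumerate}
The diagonals $X_B\to R_\pi X_U$ extend by sifted colimits to a monoidal natural
transformation $\Delta\colon X_B\to N(X)$ on pointed \emph{spaces}. For $X=T$ it is
induced by the inclusion $\OO_B\subset\pi_*\OO_U$.

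Let $\RR$ be either $\MM$ or $\EE=\MM\wedge\MM$. In the second case we write $\nu$ for the
ring map
\[\nu\wedge\nu\colon N(\EE)=N(\MM)\wedge N(\MM)\to\EE_B.\]
Both $\eta_L$ and $\eta_R$ commute with $\nu$, since $\nu$ is unital. Choose a Thom class,
that is, a map $\vartheta\colon N(T)\to T^\ell\wedge\RR_B$ whose $\RR$-linear extension is
an equivalence. For a pointed space $X$ and $y\in\RR^{2n,n}(X)$ with $n\geq0$, define
$P(y)\in\RR^{2\ell n,\ell n}(X\wedge B_+)$ to be the composite
\begin{equation}\label{eq:P}
X_B\xrightarrow{\Delta}N(X)\xrightarrow{N(y)}N(T)^{\wedge n}\wedge N(\RR)
\xrightarrow{\vartheta^n\cdot\nu}T^{\ell n}\wedge\RR_B.
\end{equation}
\begin{enumerate}
\item[(N3)] For $\RR=\MM$ and its standard Thom class, \eqref{eq:P} is the total power
operation of \cite[\S5]{VoeRed} \cite[Example 7.25]{BH}.
\end{enumerate}

\begin{remark}
The references for (N2) and (N3) are phrased for $\MM\Z$, so we explain why they apply
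modulo $\ell$. The construction of \cite[\S14.1]{BH} starts from the norm of finite
correspondences, which becomes the external product of cycles on an \'etale cover
splitting $\pi$. Pulling back cycles along an \'etale cover creates no multiplicities, so
it is injective modulo $\ell$. The norm therefore passes to correspondences with
$\Z/\ell$-coefficients. The remaining steps, which extend the norm to motives and obtain
$\nu$ by adjunction, do not depend on the coefficients. Both operations in (N3) then
descend the $\ell$th external power of a cycle along $\pi$ and apply the Thom isomorphism.
Voevodsky's construction is written for an arbitrary coefficient ring.
\end{remark}

\section{Main results}\label{sec:main}

\subsection{The formula for the right unit}

Everything rests on the next statement, whose proof occupies \S\ref{sec:formula}.

\begin{theorem}\label{thm:formula}
Assume that $k$ contains a primitive $\ell$th root of unity. Let $Y\in\SH(k)$ be finite
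and let $x\in\MM^{0,0}(Y)$. Then there are classes
$c_\theta\in\pi_{p_\theta,q_\theta}\EE$, indexed by the admissible monomials and almost
all zero, such that
\[\eta_Rx=\sum_\theta\eta_L(\theta x)\,c_\theta\quad\text{in }\EE^{0,0}(Y).\]
\end{theorem}

Regard $\EE$ as an $\MM$-module through its left factor. Lift each admissible monomial to
a map $\theta\colon\MM\to\Sigma^{p_\theta,q_\theta}\MM$ over the prime field, and use the
pullbacks of these lifts over every other base. Let
$\tilde\theta\colon\EE\to\Sigma^{p_\theta,q_\theta}\MM$ be the $\MM$-linear map with
$\tilde\theta\eta_R=\theta$.

There are finitely many admissible monomials of each weight, and $p_\theta\geq2q_\theta$.
So for each $s$ only finitely many satisfy $p_\theta-q_\theta\leq s$. By
\eqref{eq:vanishing}, the sum of the $\Sigma^{p_\theta,q_\theta}\MM$ in $\SH(k)$ is then
also their product. Thus the $\tilde\theta$ are the components of a map of $\MM$-modules
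\[\Phi\colon\EE\to\FF=\bigvee_\theta\Sigma^{p_\theta,q_\theta}\MM.\]

\begin{corollary}\label{cor:injective}
If $k$ contains a primitive $\ell$th root of unity, then $\Phi\colon[Z,\EE]\to[Z,\FF]$ is
injective for every compact $Z\in\SH(k)$.
\end{corollary}

\begin{proof}
Each $K_n$ is a filtered homotopy colimit of finite spaces. Hence any
$z\colon Z\to\MM\wedge\MM$ factors through $\id\wedge x\colon\MM\wedge Y\to\MM\wedge\MM$
for some finite $Y$ and some $x\colon Y\to\MM$. The classes $c_\theta$ of
Theorem~\ref{thm:formula} define an $\MM$-linear map $c\colon\FF\to\EE$ with
$\eta_Rx=c\,\Phi\,\eta_Rx$. An $\MM$-linear map out of $\MM\wedge Y$ is determined by its
restriction to $Y$, so $\id\wedge x=c\,\Phi\,(\id\wedge x)$. Therefore $z=c\,\Phi z$.
\end{proof}

\subsection{Independence of the admissible monomials}

The surjectivity of $\Phi$ is the classical calculation on products of $B\mu_\ell$; see
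\cite{Milnor} and \cite[\S\S11--12]{VoeRed}. We include it in the form that we need.

Let $\Lambda$ be the tensor product of the exterior $\Z/\ell$-algebra on $u_1,u_2,\dots$
and the polynomial algebra on $v_1,v_2,\dots$, with $u_j$ in bidegree $(1,1)$ and $v_j$ in
bidegree $(2,1)$. Let $\beta$ act as the graded derivation with $u_j\mapsto v_j\mapsto0$.
Let $\sum_iP^i$ act as the ring map with $u_j\mapsto u_j$ and $v_j\mapsto v_j+v_j^\ell$.

\begin{lemma}\label{lem:independent}
The admissible monomials are linearly independent as operators on $\Lambda$.
\end{lemma}

\begin{proof}
Otherwise choose a nontrivial homogeneous relation of least degree. This degree is
positive. Let $r$ be the greatest length of a monomial in the relation. Given
$w\in\Lambda$, let $u,v$ be a pair of generators $u_j,v_j$ that do not occur in $w$. We
extract the coefficient of $v^{\ell^r}$ from $\theta(vw)$ and from $\theta(uw)$.

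A reduced power multiplies the exponent of $v$ by at most $\ell$, and equality occurs only
through $P^a(v^a)=v^{\ell a}$. Only $\beta$ can turn $u$ into $v$. Both coefficients
therefore vanish if $\theta$ has length less than $r$. If $\theta$ has length $r$, they
are $\theta'\beta^{\epsilon_0}w$ and $\epsilon_0\theta'w$ respectively, where
\[\theta'=\beta^{\epsilon_r}P^{i_r-\ell^{r-1}}\cdots\beta^{\epsilon_1}P^{i_1-1}\]
(so $\theta'=1$ if $r=0$). The new exponents are nonnegative and satisfy the same
inequalities $i_{j+1}\geq\ell i_j+\epsilon_j$. So $\theta'$ is admissible once the factors
$P^0$ are deleted, and $\theta'$, $r$ and $\epsilon_0$ determine $\theta$.

If some monomial of length $r$ in the relation has $\epsilon_0=1$, apply the relation to
$uw$. If not, then $r>0$, and we apply it to $vw$. In both cases we get a nontrivial
relation of smaller degree among the $\theta'$, which is a contradiction.
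\end{proof}

\begin{proposition}\label{prop:section}
The map $\Phi$ has a section in $\SH(k)$.
\end{proposition}

\begin{proof}
By (V2), $\MM\wedge(B_m^n)_+$ is a free $\MM$-module, with basis dual to the monomials in
$u_1,v_1,\dots,u_n,v_n$ that have degree at most $1$ in each $u_j$ and less than $m$ in
each $v_j$. By (V3), the ideal of $\HH^{**}(B_m^n)$ generated by $\HH^{*,>0}(k)$ is stable
under $\beta$ and the $P^i$, and modulo this ideal they act by the same rules as on
$\Lambda$.

Fix a bidegree $(p,q)$. Let $w,w'\in\Lambda$ be monomials with $|w'|=|w|+(p,q)$, and take
$m$ and $n$ large. The map
\[\id\wedge w\colon\MM\wedge(B_m^n)_+\to\MM\wedge\Sigma^{|w|}\MM\]
sends the basis element dual to $w'$ to a class $\omega\in\pi_{p,q}\EE$. For $\theta$ of
bidegree $(p,q)$, the element $\tilde\theta(\omega)\in\HH^{0,0}(k)=\Z/\ell$ is, up to a
fixed sign, the coefficient of $w'$ in $\theta(w)\in\Lambda$. By
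Lemma~\ref{lem:independent}, these functionals span the dual of the vector space on the
admissible monomials of bidegree $(p,q)$.

Write $[\theta]$ for the generators of $\pi_{**}\FF$. Taking linear combinations of the
classes $\omega$, we find for each $\theta$ an element in the image of $\Phi$ of the form
\[[\theta]+\sum_\sigma a_\sigma[\sigma],\qquad
a_\sigma\in\HH^{p_\sigma-p_\theta,\,q_\sigma-q_\theta}(k),\]
where $\sigma$ runs over admissible monomials of other bidegrees. By \eqref{eq:vanishing},
$a_\sigma\neq0$ forces $q_\sigma>q_\theta$ and $p_\sigma-q_\sigma\leq p_\theta-q_\theta$.
Descending induction on the weight, within each finite set
$\{\theta\mid p_\theta-q_\theta\leq s\}$, shows that every $[\theta]$ is in the image.
Since $\FF$ is free on the $[\theta]$, their preimages define a section.
\end{proof}

\subsection{Proof of the main theorem}

Let $k_0$ be the prime field of $S$ and let $k=k_0(\zeta)$, with $\zeta$ a primitive
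$\ell$th root of unity. By Corollary~\ref{cor:injective} and
Proposition~\ref{prop:section}, $\Phi$ is an equivalence over $k$.

Let $C$ be the cofiber of $\Phi$ over $k_0$. It vanishes over $k$, so
$C\wedge(\Spec k)_+=0$. View $\Spec k$ as a closed point of $\PP^1_{k_0}$ and consider
\[T\simeq\PP^1\to\PP^1/(\PP^1-\Spec k)\simeq T\wedge(\Spec k)_+\to T.\]
This composite pulls $t$ back to the class of the closed point, which is $[k:k_0]\,t$.
Since $[k:k_0]$ divides $\ell-1$, the composite acts invertibly on every $\MM$-module.
Hence $C$ is a retract of $C\wedge(\Spec k)_+$, and $C=0$.

Pulling back from $k_0$ to $S$ gives an equivalence
$\EE\simeq\bigvee_\theta\Sigma^{p_\theta,q_\theta}\MM$ over $S$ with components
$\tilde\theta$. This proves (3). It also gives
\[\MM^{p,q}\MM=[\EE,\Sigma^{p,q}\MM]_\MM
=\prod_\theta\HH^{p-p_\theta,\,q-q_\theta}(S)\cdot\theta.\]
Only the finitely many $\theta$ with $q_\theta\leq q$ contribute. So the admissible
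monomials are a basis of $\MM^{**}\MM$, and (1) will follow from (2).

The map in (2) is onto by \S\ref{sub:operations}. Let $\phi$ be in its kernel, so that
$\phi$ vanishes on each $T^{-n}\wedge K_n$. Its $\MM$-linear extension to $\EE$ vanishes
on each $\MM\wedge T^{-n}\wedge K_n$, and hence on $\pi_{**}\EE$. By (3), $\EE$ is a free
$\MM$-module, so this extension is zero and $\phi=0$. \qed

\section{Proof of the formula for the right unit}\label{sec:formula}

In this section $k$ contains a primitive $\ell$th root of unity, and $\RR$ is $\MM$ or
$\EE$.

\subsection{The stable power operation}

Put $\bar u=\eta_Ru$ and $\bar v=\eta_Rv$ if $\RR=\EE$, and put $\bar u=u$ and $\bar v=v$
if $\RR=\MM$. For a spectrum $Y$ define
\[\widehat\RR^{**}(Y)=\Bigl(\lim_m\RR^{**}(Y\wedge B_{m+})\Bigr)[\bar v^{-1}],\]
the limit being formed in each bidegree. These groups have external products, defined with
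the diagonal of $B_m$. We apply (V2), now regarding $\EE$ as an $\MM$-module through its
\emph{right} factor. It shows that every homogeneous element has a unique expansion
\[z=\sum_{j\gg-\infty}(a_j+b_j\bar u)\,\bar v^j,\qquad a_j,b_j\in\RR^{**}(Y).\]
We call $\ct(z)=a_0$ the \emph{constant term}. For $a\in\RR^{**}(Y')$ we have
\begin{equation}\label{eq:linear}
\ct(a\times z)=a\times\ct(z).
\end{equation}
The classes $\eta_Lv$ and $\eta_Rv$ are the Euler classes of one line bundle for two Thom
classes. Two Thom classes differ by a unique unit, so $\eta_Lv$ is a multiple of $\bar v$
by a unit of $\lim_m\EE^{0,0}(B_{m+})$. Therefore $\eta_L$, as well as $\eta_R$, induces a
multiplicative map $\widehat\MM^{**}(Y)\to\widehat\EE^{**}(Y)$.

\begin{proposition}\label{prop:St}
For finite spectra $Y$ there are maps $\St\colon\RR^{0,0}(Y)\to\widehat\RR^{0,0}(Y)$ with
the following properties.
\begin{enumerate}
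\item $\St$ is natural and additive, and $\St(y\times y')=\St(y)\times\St(y')$.
\item $\St\eta_L=\eta_L\St$ and $\St\eta_R=\eta_R\St$.
\item For $x\in\MM^{0,0}(Y)$, $\St(x)$ is the finite sum
\[\St(x)=\sum_{i\geq0}\bigl(P^i(x)\pm\beta P^i(x)\,uv^{-1}\bigr)(-v^{\ell-1})^{-i}.\]
In particular, $\ct(\St x)=x$.
\item If $Y$ is a finite pointed space, then $\ct(\St y)=y^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply \eqref{eq:P} to the coverings $\pi\colon U_m\to B_m$, using the standard Thom class
for $\MM$ and its image under $\eta_R$ for $\EE$. By base change the classes $P(y)$ are
compatible in $m$. They are natural for maps of pointed spaces, and
\begin{equation}\label{eq:Pmult}
P(y\times y')=P(y)\times P(y'),\qquad P(t)=t\,e,\qquad\text{where }e=-\bar v^{\ell-1}.
\end{equation}
The first identity holds because $N$ and $\Delta$ are monoidal and $\nu$ is a ring map.
For the second, $P(t)$ is the restriction of $\vartheta$ along $\OO\subset\pi_*\OO$. The
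complement of $\OO$ is the sum of the line bundles given by the nontrivial characters of
$\mu_\ell$, and its Euler class is $(\ell-1)!\,\bar v^{\ell-1}=e$.

Given $y\in\RR^{0,0}(Y)$, choose a finite space $X$ and an isomorphism
$\alpha\colon X\to Y\wedge T^n$ in $\SH(k)$ with $n\geq0$. Define $\St(y)$ by
\begin{equation}\label{eq:St}
\alpha^*\bigl(\St(y)\times t^n\bigr)=e^{-n}P\bigl(\alpha^*(y\times t^n)\bigr).
\end{equation}
By \eqref{eq:Pmult}, replacing $\alpha$ with $\alpha\wedge T$ does not change $\St(y)$.

(1) Let $f\colon Y'\to Y$ be a map, and let $\alpha'$ be a choice for $Y'$. After smashing
with powers of $T$, we may assume that $n'=n$ and that $\alpha^{-1}(f\wedge T^n)\alpha'$
is a map of spaces (\S\ref{sub:spectra}). The naturality of $P$ then gives
$\St(f^*y)=f^*\St(y)$. The case $f=\id$ shows that $\St$ does not depend on $\alpha$.
Multiplicativity follows from \eqref{eq:Pmult}, on using $\alpha\wedge\alpha'$ for
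$Y\wedge Y'$. For additivity, consider the class $(y,y')$ on $Y\vee Y$. Restricting to the
two summands shows that $\St(y,y')=(\St y,\St y')$, and we pull this back along the stable
diagonal $Y\to Y\vee Y$.

(2) Since $\eta_R$ commutes with $\nu$ and preserves the chosen Thom classes, it commutes
with $\St$. The same would hold for $\eta_L$ if we had used the Thom class coming from the
left factor. But \eqref{eq:St} does not depend on the Thom class: multiplying $\vartheta$
by a unit $g$ multiplies $P$ by $g^n$ in bidegree $(2n,n)$, and multiplies the class $e$
defined by $P(t)=te$ by $g$.

(3) This follows from (N3), (V4) and the bistability of $P^i$ and $\beta$.

(4) Here we can take $n=0$, so $\St(y)=P(y)$ has no negative powers of $\bar v$. As
$\bar u$ and $\bar v$ vanish at the base point, the constant term is the restriction of
$P(y)$ to that point. There the covering is trivial, $\Delta$ is the diagonal
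$Y\to Y^{\wedge\ell}$, and $\nu$ is the product.
\end{proof}

\subsection{The cells of $\MM$}

A \emph{positive cell} is a spectrum $\Sigma^iX_+$ with $X$ smooth and $i\geq1$. Let $\CC$
be the smallest class of spectra that contains $0$ and the positive cells and is closed
under extensions. Its members are finite. Let $\overline\MM$ be the cofiber of the unit
$\one\to\MM$.

\begin{lemma}\label{lem:cells}
Every map from a compact spectrum to $\overline\MM$ factors through a member of $\CC$.
\end{lemma}

\begin{proof}
By \eqref{eq:vanishing}, $\underline\pi_i(\MM)=0$ for $i\neq0$, and
$\underline\pi_0(\one)\to\underline\pi_0(\MM)=\Z/\ell$ is onto. So by
Theorem~\ref{thm:LM}, $C_0=\overline\MM$ is effective and $\underline\pi_i(C_0)=0$ for
$i\leq0$.

Define cofiber sequences $F_n\to C_n\to C_{n+1}$ inductively, where $F_n\to C_n$ is the
sum of all maps from positive cells to $C_n$. Then $C_\infty=\hocolim_nC_n$ is effective.
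The sheaf $\underline\pi_i(C_\infty)$ vanishes for $i\geq1$ by construction, and for
$i\leq0$ by Theorem~\ref{thm:LM} (2). By Nisnevich descent, $[\Sigma^iX_+,C_\infty]=0$ for
all $i\in\Z$ and all smooth $X$. An effective spectrum with this property is zero.

Consequently, a map from a compact spectrum to $\overline\MM$ lifts to the fiber $G_n$ of
$C_0\to C_n$ for some $n$. We have $G_0=0$ and cofiber sequences $G_n\to G_{n+1}\to F_n$.
It remains to show that every map from a compact spectrum to $G_n$ factors through $\CC$,
which is a standard induction on $n$. Given $f\colon Y\to G_{n+1}$ with $Y$ compact, the
composite $Y\to F_n$ factors through a finite sum $W''$ of positive cells. The fiber $Y'$
of $Y\to W''$ is compact, and $f|_{Y'}$ lifts to $G_n$, so $f|_{Y'}$ factors through some
$W'\in\CC$. Then $f$ factors through the homotopy pushout of $W'\leftarrow Y'\to Y$, which
is an extension of $W''$ by $W'$.
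\end{proof}

\subsection{End of the proof}

For finite $Y$, consider the natural additive operation
\[\Theta=\ct\circ\St\colon\EE^{0,0}(Y)\to\EE^{0,0}(Y).\]

\begin{lemma}\label{lem:iterate}
For every $x\in\MM^{0,0}(Y)$ there is an $r$ such that $\eta_Rx=\Theta^r(\eta_Lx)$.
\end{lemma}

\begin{proof}
Cup products vanish on the suspension of a pointed space. So by
Proposition~\ref{prop:St} (4), $\Theta$ is zero on every positive cell. Suppose that
$W'\to W\to W''$ is a cofiber sequence of finite spectra, with $\Theta^a=0$ on $W'$ and
$\Theta^b=0$ on $W''$. For $y\in\EE^{0,0}(W)$, the class $\Theta^ay$ vanishes on $W'$ and
hence comes from $W''$, so $\Theta^{a+b}y=0$. Thus $\Theta$ is nilpotent on $\EE^{0,0}(W)$
for every $W\in\CC$.

The map $\eta_R-\eta_L\colon\MM\to\EE$ vanishes on $\one$, so it factors through
$\overline\MM$. By Lemma~\ref{lem:cells}, the class $\eta_Rx-\eta_Lx$ is pulled back from
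a member of $\CC$. Therefore $\Theta^r(\eta_Rx)=\Theta^r(\eta_Lx)$ for some $r$. Finally,
$\ct$ commutes with $\eta_R$ by the choice of $\bar u$ and $\bar v$. So
Proposition~\ref{prop:St} (2) and (3) give
\[\Theta(\eta_Rx)=\eta_R\ct(\St x)=\eta_Rx.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $D\subset\EE^{0,0}(Y)$ be the subgroup generated by the classes $\eta_L(\theta x)\,c$
with $\theta\in\AAA^{p,q}$ and $c\in\pi_{p,q}\EE$, for all $(p,q)$. By (V1), it is already
generated by those classes in which $\theta$ is an admissible monomial. So we must show
that $\eta_Rx\in D$. Since $\eta_Lx\in D$, Lemma~\ref{lem:iterate} reduces this to showing
that $\Theta(D)\subset D$.

Take a generator $\eta_L(w)\,c$ with $w=\theta x$, and write $Y=Y'\wedge S^{p,q}$. Then
$w\in\MM^{0,0}(Y')$ and $c\in\EE^{0,0}(S^{p,q})$, and the generator is $\eta_Lw\times c$.
By Proposition~\ref{prop:St} (3), $\St(w)$ is a finite sum $\sum_j\theta_j(w)\,b_j$ with
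$\theta_j\in\AAA^{**}$ and $b_j\in\widehat\MM^{**}(\one)$. Parts (1) and (2) of that
proposition, together with \eqref{eq:linear}, give
\begin{align*}
\Theta(\eta_Lw\times c)&=\ct\bigl(\eta_L(\St w)\times\St c\bigr)\\
&=\sum_j\eta_L(\theta_jw)\times\ct\bigl(\eta_L(b_j)\St c\bigr).
\end{align*}
In each term, $\theta_jw=\pm\theta_j\theta x$, and the second factor lies in
$\EE^{**}(S^{p,q})\cong\pi_{**}\EE$. Hence the sum belongs to $D$.
\end{proof}

\section{Applications}\label{sec:applications}

The equivalence $\Phi$ also yields the description of co-operations in \cite[\S5]{HKO}.

\begin{corollary}
Let $S$ and $\ell$ be as in Theorem~\ref{thm:main}. Then $\MM_{**}\MM$ is a free left
$\MM_{**}$-module with a basis dual to the admissible monomials. For every $Y\in\SH(S)$,
the product map
\[\MM_{**}\MM\otimes_{\MM_{**}}\MM_{**}Y\to\pi_{**}(\MM\wedge\MM\wedge Y)\]
is bijective, and so $\MM_{**}Y$ is a comodule over $\MM_{**}\MM$.
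\end{corollary}

\begin{proof}
The basis consists of the classes $\Phi^{-1}[\theta]$. Exchanging the two factors shows
that $\MM\wedge\MM$ is also free as a right $\MM$-module, which gives the second
assertion.
\end{proof}

\end{document}
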